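\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\bF}{\mathbf F}
\newcommand{\eW}{\widetilde W}
\newcommand{\bas}{b_{\mathrm b}}
\newcommand{\ex}{\varepsilon}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

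\title[Components of affine Deligne--Lusztig varieties]{Dimensions of all irreducible components of affine Deligne--Lusztig varieties: \\ a comparison with the basic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group and let $X_x(b)$ be an affine Deligne--Lusztig variety in its affine flag variety. G\"ortz, Haines, Kottwitz, and Reuman predicted that for long $x$ the dimension of $X_x(b)$ differs from its value in the basic case by an explicit shift. Mili\'cevi\'c, Schwer, and Thomas proved this for many pure translations. These varieties need not be equidimensional. We prove that the same shift matches the dimensions of \emph{all} irreducible components, for every $b$ and every sufficiently long $x$, inside or outside the shrunken Weyl chambers. More generally, finitely many pairs $(x,b)$ determine the set of component dimensions for all pairs. For $x=t^\lambda w_0$ in $\mathrm{SL}_n$ with $\lambda$ sufficiently regular and $\nu_b\le\lambda-2\rho^\vee$, this set consists of exactly $\lfloor (n-2)^2/4\rfloor+1$ consecutive integers.
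\end{abstract}

\maketitle

\section{Introduction}

Affine Deligne--Lusztig varieties, introduced by Rapoport \cite{Rap}, describe how Newton strata meet Kottwitz--Rapoport strata in Shimura varieties and in moduli spaces of shtukas. Unlike their classical counterparts, they can have irreducible components of different dimensions. A dimension formula records only the largest of these. This paper concerns all of them.

\subsection{History of the problem}

Let $k=\overline{\mathbb F}_q$, $F=k((t))$, and $\cO=k[[t]]$, and let $\sigma$ be the Frobenius. Let $G$ be a split connected reductive group over $\mathbb F_q$ with irreducible root system. Write $W_0$ for its Weyl group, $\eW$ for its extended affine Weyl group, and $I$ for the standard Iwahori subgroup. For $x\in\eW$ and $b\in G(F)$, put
\[ X_x(b)=\{hI\in G(F)/I \mid h^{-1}b\sigma(h)\in IxI\}. \]
Let $\nu_b$, $\kappa(b)$, and $\df(b)$ be the Newton point, Kottwitz point, and defect of $b$. Let $\bas$ be a basic element with $\kappa(\bas)=\kappa(b)$.

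\begin{conjecture}[{\cite[Conjecture 9.5.1(b)]{GHKR}}]\label{conj}
There is an $N_b$ such that, for $\ell(x)>N_b$, the variety $X_x(b)$ is nonempty exactly when $X_x(\bas)$ is, and then
\[ \dim X_x(b)=\dim X_x(\bas)-\tfrac12\big(\langle2\rho,\nu_b\rangle+\df(b)-\df(\bas)\big). \]
\end{conjecture}

The main theorem of Mili\'cevi\'c, Schwer, and Thomas \cite{MST1} treats $x=t^\lambda w$ with $\lambda-2\rho^\vee$ dominant, and dominant translations $b=t^\mu$ with $\mu\le\lambda-2\rho^\vee$. Under two further hypotheses on the position of $b$, they show that if $X_x(1)$ is nonempty then so is $X_x(b)$, and its dimension is $\langle\rho,\lambda-\mu\rangle$. They reach some further classes in \cite{MST2}. He \cite{He2} determined nonemptiness and dimension for all $x\in W_0t^\lambda W_0$ in the shrunken Weyl chambers and all $b$ with $\nu_b\le\lambda-2\rho^\vee$. Schremmer \cite{Sch} did so for all $b$ when $\lambda$ is sufficiently regular.

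Much less is known about the smaller components. G\"ortz and He \cite[Section 5]{GH} found an $X_x(1)$ that is not equidimensional, and Trentin and Viehmann \cite{TV} related such examples to failures of the closure relations among Newton strata. Mili\'cevi\'c and Viehmann \cite{MV} proved equidimensionality when $x$ is cordial. The recent counting formulas of Sadhukhan \cite{Sad} concern the components of top dimension.

\subsection{Key ideas in this approach}

Folded galleries and Deligne--Lusztig reduction cut $X_x(b)$ into pieces of known dimension. They do not say whether a small piece is a component or lies in the closure of a larger piece. We instead study the \emph{local} dimension of $X_x(b)$, viewed as a function of $g=h^{-1}b\sigma(h)$. After normalization, this function depends only on $g$ modulo a fixed congruence subgroup $K_n$. In addition, each coset $K_ng$ meets many $\sigma$-conjugacy classes. Together these facts transport local dimensions from one class to another.

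To obtain uniformity in $x$, we approximate an arbitrary sequence in $G(F)$ by elements of $\eW$. This step adapts the canonical filtration behind Lusztig's $G$-stable pieces \cite{Lus} and algebraic zip data \cite{PWZ}. Near these elements we use a torus degeneration, in the spirit of the jet-theoretic proof of inversion of adjunction \cite{EMY}. We also use Viehmann's method of deducing closure relations from purity and a dimension bound \cite{Vie1,MV}.

\subsection{Summary of main results}

Write $\Dim X$ for the set of dimensions of the irreducible components of $X$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\varpi_1,\dots,\varpi_r$ the fundamental weights. For $x\in W_0t^\lambda W_0$ with $\lambda$ dominant, put
\[ \gap_i(b)=\langle\varpi_i,\lambda-\nu_b\rangle,\qquad
\cD(x,b)=\Dim X_x(b)-\langle\rho,\lambda-\nu_b\rangle+\tfrac12\df(b). \]
The constants in the following theorems depend only on $G$ and $q$.

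\begin{thmi}\label{A}
There is a constant $C$ such that, for all $x\in\eW$ and $b\in G(F)$ with $\gap_i(b)\ge C$ for every $i$,
\[ \Dim X_x(b)=\Dim X_x(\bas)-\tfrac12\big(\langle2\rho,\nu_b\rangle+\df(b)-\df(\bas)\big). \]
In particular, $X_x(b)$ is equidimensional if and only if $X_x(\bas)$ is. The hypothesis holds whenever $\ell(x)>N_b$, for a bound $N_b$ that is linear in $\langle\rho,\nu_b\rangle$.
\end{thmi}

Conjecture~\ref{conj} compares the largest elements of these two sets. Theorem~\ref{A} is a special case of the next result, which places no restriction on the size of $x$ or $b$.

\begin{thmi}\label{B}
There is a constant $C$ with the following property. Let $x=ut^\lambda v$ and $x'=ut^{\lambda'}v$, with $u,v\in W_0$ and $\lambda,\lambda'$ dominant. Let $\kappa(b)=\kappa(x)$ and $\kappa(b')=\kappa(x')$. Suppose that for every $i$
\begin{align*}
\min\{\langle\alpha_i,\lambda\rangle,C\}&=\min\{\langle\alpha_i,\lambda'\rangle,C\},\\
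\min\{\langle\varpi_i,\lambda-\nu_b\rangle,C\}&=\min\{\langle\varpi_i,\lambda'-\nu_{b'}\rangle,C\}.
\end{align*}
Then $\cD(x,b)=\cD(x',b')$.
\end{thmi}

Newton points have bounded denominators, so finitely many varieties determine $\Dim X_x(b)$ for all pairs $(x,b)$. They play the role that the varieties $X_{t^{2\rho^\vee}w}(1)$ play in \cite{MST1}. The comparison also holds point by point. Let $K_n$ be the kernel of $G(\cO)\to G(\cO/t^n)$.

\begin{thmi}\label{C}
There is an $n$ such that, for all $x$, $b$, and $hI\in X_x(b)$, the number
\[ \dim_{hI}X_x(b)+\langle\rho,\nu_b\rangle+\tfrac12\df(b) \]
depends only on the coset $K_n\,h^{-1}b\sigma(h)$.
\end{thmi}

These constants come from a compactness argument and are not effective. In the explicit range of \cite{MST1} and \cite{He2} we prove one inclusion.

\begin{thmi}\label{D}
Let $x\in W_0t^\lambda W_0$ lie in a shrunken Weyl chamber. If $[b]\le[b']$ and $\nu_{b'}\le\lambda-2\rho^\vee$, then $\cD(x,b)\subseteq\cD(x,b')$.
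\end{thmi}

Finally, in type $A$ we compute the whole set for the family on which the constructions of \cite{MST1} are built.

\begin{thmi}\label{E}
Let $G=\mathrm{SL}_n$ and $x=t^\lambda w_0$, with all $\langle\alpha_i,\lambda\rangle$ sufficiently large. For every $b$ with $\nu_b\le\lambda-2\rho^\vee$,
\[ \Dim X_x(b)=\Big\{\langle\rho,\lambda-\nu_b\rangle-\tfrac12\df(b)-j\ \Big|\ j=0,1,\dots,\big\lfloor (n-2)^2/4\big\rfloor\Big\}. \]
\end{thmi}

\subsection{Outline of proof and organization of the paper}

Section~\ref{sec:prelim} translates the problem into one about Newton strata. Section~\ref{sec:models} studies these strata near certain model elements, and Section~\ref{sec:approx} approximates arbitrary sequences by model elements. Section~\ref{sec:cosets} combines the two to describe the classes that meet a coset $K_ng$. We prove Theorems~\ref{A}--\ref{C} in Section~\ref{sec:main}, and Theorems~\ref{D} and~\ref{E} in Section~\ref{sec:shrunken}.

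\section{Preliminaries on Newton strata}\label{sec:prelim}

This section fixes notation, states the results that we quote, and draws some first consequences.

\subsection{Root systems and Newton points}

Fix a split maximal torus and a Borel subgroup $T\subset B=TU$, with root system $\Phi$. We take $\varpi_i\in\mathbb Q\Phi$. For $J\subseteq\{1,\dots,r\}$, let $P_J=M_JN_J$ be the standard parabolic, $P_J^-=M_JN_J^-$ its opposite, and $\Phi_J$ the root system of $M_J$. Put $K=G(\cO)$. As in \cite[Section 2]{MST1}, the group $I\subset K$ is the preimage of the opposite Borel $B^-(k)$, so the base alcove is dominant. For a subgroup $H$ of $G$, put $I_H=I\cap H(F)$. We write $\dot x$ for a representative of $x\in\eW$. Conjugation of elements of $G(F)$ always means $\sigma$-conjugation.

A class $[b]$ is determined by $\nu_b$ and $\kappa(b)$. We write $[b]\le[b']$ if $\kappa(b)=\kappa(b')$ and $\nu_b\le\nu_{b'}$. An index $i$ is a \emph{break point} of $b$ if $\langle\alpha_i,\nu_b\rangle>0$. When we work inside $Kt^\lambda K$, gaps are taken with respect to $\lambda$, and we put
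\[ L(b)=\sum_{i=1}^r\lceil\gap_i(b)\rceil. \]
The following facts about classes with Kottwitz point $\kappa(t^\lambda)$ are standard; see \cite{Cha,Kot} and \cite[Section 3]{Vie2}.
\begin{enumerate}
\item[(N1)] If $i$ is a break point of $b$, then $\gap_i(b)$ is an integer.
\item[(N2)] We have $[b]\le[b']$ if and only if $\gap_i(b)\ge\gap_i(b')$ at every break point $i$ of $b$.
\item[(N3)] We have $L(b)=\langle\rho,\lambda-\nu_b\rangle+\frac12\df(b)$. If $[b]\le[b']$, then every maximal chain from $[b]$ to $[b']$ has length $L(b)-L(b')$.
\end{enumerate}

\subsection{Local dimensions and the excess}

A subset of $Kt^\lambda K$ is \emph{admissible} if it is a union of cosets of some $K_n$. Its closure, components, and codimension are computed in the variety $Kt^\lambda K/K_n$ for large $n$. We write $\codim_gZ$ for the least codimension of a component of $Z$ through $g$, and $\codim Z$ for the least codimension of any component. The ambient space is $IxI$ or $I$, whichever contains $Z$.

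Fix $x\in W_0t^\lambda W_0$. The Newton strata $\cN_b=IxI\cap[b]$ are admissible, and finitely many are nonempty. The union $\cN_{\le b}$ of the strata with class at most $[b]$ is closed, and $\cN_b$ is open in it. We write $[b_Y]$ for the generic class of an irreducible subset $Y$.

\begin{thm}\label{quoted}
Let $x\in\eW$ and $b\in G(F)$.
\begin{enumerate}
\item \cite[Theorem 3.10 and Corollary 3.11]{MV} If $g=h^{-1}b\sigma(h)$ lies in $IxI$, then
\[ \dim_{hI}X_x(b)=\ell(x)-\langle2\rho,\nu_b\rangle-\codim_g\cN_b. \]
\item \cite[Corollary 10.4]{He1} We have $\dim X_x(b)\le\frac12(\ell(x)+\ell(w_0)-\df(b))-\langle\rho,\nu_b\rangle$.
\item \cite[Theorem 6.1]{He1} The nonemptiness and dimension of $X_x(b)$ depend only on $x$, $\nu_b$, and $\kappa(b)$, and not on $q$.
\end{enumerate}
\end{thm}

\begin{definition}
The \emph{excess} of $g\in IxI$ is the integer $\ex(g)=L(g)-\codim_g\cN_{\le g}$.
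\end{definition}

The excess is invariant under conjugation by $I$. By Theorem~\ref{quoted}(1) and (N3),
\begin{equation}\label{Dex}
\cD(x,b)=\{\ex(g)+\ell(x)-\langle2\rho,\lambda\rangle\mid g\in\cN_b\}.
\end{equation}
Since $\ell(x)\ge\langle2\rho,\lambda\rangle-\ell(w_0)$, Theorem~\ref{quoted}(2) gives
\begin{equation}\label{bound}
\ex(g)\le\ell(w_0).
\end{equation}
If $Y\subseteq IxI$ is closed, irreducible, and admissible, then $Y\subseteq\cN_{\le b_Y}$. Hence
\begin{equation}\label{generic}
\ex(g)\ge L(b_Y)-\codim Y\quad\text{for general } g\in Y.
\end{equation}

\begin{lemma}\label{cosets}
Let $g\in IxI$.
\begin{enumerate}
\item Let $Z$ be a union of Newton strata, and put $Z'=\{z\in I\mid zg\in Z\}$. Then $g\in\overline Z$ if and only if $1\in\overline{Z'}$, and in that case $\codim_g\overline Z=\codim_1\overline{Z'}$. The same holds with $K$ in place of $I$.
\item Put $\cT_n(g)=\{hzg\sigma(h)^{-1}\mid h\in K,\ z\in K_n\}$. If $g$ lies in the closure of $\cT_n(g)\cap[b]$, then it lies in the closure of $K_ng\cap[b]$.
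\end{enumerate}
\end{lemma}

\begin{proof}
The orbit map of an algebraic group is flat onto the orbit, so pulling back along it preserves closures and local codimensions.

For (1), apply this to $(z_1,z_2)\mapsto z_1gz_2$. The element $z_1gz_2$ is conjugate to $\sigma^{-1}(z_2)z_1g$. So the homeomorphism $(z_1,z_2)\mapsto(\sigma^{-1}(z_2)z_1,z_2)$ carries the preimage of $Z$ onto $Z'\times I$.

For (2), the set $\cT_n(g)$ is the orbit of $g$ under the group of pairs $(h_1,h_2)\in K\times K$ with $h_2\in\sigma(h_1)K_n$. The map $(h,z)\mapsto(hz,\sigma(h))$ is a homeomorphism from $K\times K_n$ onto this group. In these coordinates the preimage of $[b]$ is $K\times\{z\in K_n\mid zg\in[b]\}$.
\end{proof}

\subsection{Consequences of purity}

We use Viehmann's purity theorem \cite[Theorem 1]{Vie1} in the following form. If $Y$ is irreducible and $i$ is a break point of $b_Y$, then the locus in $Y$ where $\gap_i$ exceeds $\gap_i(b_Y)$ is empty or of pure codimension one.

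\begin{lemma}\label{purity}
Let $Y\subseteq IxI$ be closed, irreducible, and admissible, and let $[b]\le[b_Y]$. Then every component $Z$ of $Y\cap\cN_{\le b}$ has codimension at most $L(b)-L(b_Y)$ in $Y$.
\end{lemma}

\begin{proof}
We drop the assumption $[b]\le[b_Y]$ and prove the bound
\[ \delta(Y)=\sum_i\max\{0,\lceil\gap_i(b)\rceil-\lceil\gap_i(b_Y)\rceil\} \]
by induction on the codimension. If $Z\ne Y$, then $[b_Y]\not\le[b]$. By (N2) there is a break point $i$ of $b_Y$ with $\gap_i(b_Y)<\gap_i(b)$. By purity, $Z$ lies in an irreducible divisor $Y'\subset Y$ with $\gap_i(b_{Y'})>\gap_i(b_Y)$. By (N1), we have $\delta(Y')\le\delta(Y)-1$. Now apply the inductive hypothesis to $Z\subseteq Y'$.
\end{proof}

\begin{lemma}\label{lift}
Let $g\in IxI$ and $[g]\le[b]$. Suppose that $\cN_{b_1}\subseteq\overline{\cN_{b_2}}$ whenever $[g]\le[b_1]\le[b_2]\le[b]$. Then
\[ \ex(g)=L(b)-\codim_g\cN_{\le b}, \]
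and $\ex(g)=\ex(g')$ for some $g'\in\cN_b$.
\end{lemma}

\begin{proof}
Let $Y$ be a component of $\cN_{\le b}$ through $g$ of least codimension. Since $[g]\le[b_Y]\le[b]$, we have $Y\subseteq\overline{\cN_b}$, and so $[b_Y]=[b]$. A general $g'\in Y$ therefore has excess $L(b)-\codim Y$. Lemma~\ref{purity} gives $\ex(g)\ge L(b)-\codim Y$.

For the other inequality, choose a chain $[g]=[b_0]<\dots<[b_l]=[b]$ with $l=L(g)-L(b)$. Each component of $\overline{\cN_{b_j}}$ is properly contained in a component of $\overline{\cN_{b_{j+1}}}$. Hence $\codim Y\le\codim_g\cN_{\le g}-l$.
\end{proof}

\subsection{Gaps modulo a power of $t$}

Let $\phi$ be a $\sigma$-linear endomorphism of $\cO^d$, not necessarily injective. Write $\val\phi$ for the least valuation of a matrix entry, and put $s(\phi)=\lim_j\val(\phi^j)/j\in[0,\infty]$. If $\phi$ is injective, this is its smallest Newton slope. The next lemma is a variant of Katz's sharp slope estimate \cite[1.5.1]{Kat}.

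\begin{lemma}\label{katz}
For real $\beta\ge0$, the condition $s(\phi)\ge\beta$ is Zariski closed. If $n\ge d\beta$, it depends only on $\phi$ modulo $t^n$.
\end{lemma}

\begin{proof}
We claim that $s(\phi)\ge\beta$ if and only if
\begin{equation}\label{slope}
\val(\phi^j)\ge(j-d+1)\beta\quad\text{for all } j\ge0.
\end{equation}
One direction is clear. Suppose that $s(\phi)\ge\beta$, and let $0\ne v\in\cO^d$. Let $\phi^lv=\sum_{j<l}a_j\phi^jv$ be the first linear relation, so that $l\le d$. If all $a_j$ vanish, then $\phi^dv=0$. Otherwise put $\beta'=\min_j\val(a_j)/(l-j)$, and adjoin a $\sigma$-fixed root of $t$ so that $t^{\beta'}$ is defined. In the basis $t^{-j\beta'}\phi^jv$, $j<l$, the operator $t^{-\beta'}\phi$ has an integral companion matrix whose last column has nonzero reduction. The $l$th power of the reduction is then nonzero, so the reduction is not nilpotent. Thus $\beta'\ge s(\phi)\ge\beta$. Integrality gives $\val(\phi^jv)\ge(j-l+1)\beta'$, and \eqref{slope} follows.

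The conditions \eqref{slope} are closed. Suppose that they hold and that $\val\psi\ge d\beta$. A word of length $j$ in $\phi$ and $\psi$ that contains $\psi$ exactly $c$ times has valuation at least
\[ (j-c)\beta-(c+1)(d-1)\beta+cd\beta=(j-d+1)\beta. \]
So $\phi+\psi$ also satisfies \eqref{slope}.
\end{proof}

Let $f$ be the index of connection of $\Phi$, and let $V_i$ be the irreducible representation of $G$ with lowest weight $-f\varpi_i$. Put $D=f\max_i\dim V_i$. For $g\in Kt^\lambda K$, the operator
\[ \phi_i(g)=t^{f\langle\varpi_i,\lambda\rangle}g\sigma \]
preserves $V_i\otimes\cO$, and $s(\phi_i(g))=f\gap_i(g)$. By Lemma~\ref{katz},
\begin{equation}\label{level}
\min\{\gap_i(g),n/D\}\ \text{ depends only on $\phi_i(g)$ modulo $t^n$.}
\end{equation}
In particular, this truncated gap is constant on $K_ng$.

\subsection{A small class in each double coset}

Let $P=MN$ be a parabolic subgroup with $T\subseteq M$. Recall that $x$ is a \emph{$P$-alcove} if $\dot x\in M(F)$ and $\dot xI_N\dot x^{-1}\subseteq I_N$. In that case every element of $IxI$ is conjugate to an element of $I_MxI_M$, by \cite[Theorem 2.1.2]{GHKR}. If $x$ is not a $P$-alcove for any $P\ne G$, then $IxI$ contains a basic element, by \cite[Theorem A]{GHN}. Both results also apply to Levi subgroups of $G$.

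\begin{lemma}\label{minimal}
There is a $g^0\in IxI$ such that $\gap_i(g)\le\langle\varpi_i,2\rho^\vee\rangle$ for every break point $i$ of $g^0$ and every $g\in IxI$.
\end{lemma}

\begin{proof}
Choose $P=MN$ minimal such that $x=t^\mu w$ is a $P$-alcove. If $x$ were a $Q$-alcove in $M$ for a proper parabolic $Q$ of $M$, it would be a $QN$-alcove. So $I_MxI_M$ contains an element $g^0$ that is basic in $M$.

Let $\chi$ be the indicator function of the positive roots. The $P$-alcove condition says that
\begin{equation}\label{alcove}
\langle\alpha,\mu\rangle\ge\chi(\alpha)-\chi(w^{-1}\alpha)\quad\text{for all roots $\alpha$ of $N$.}
\end{equation}
Write $P=uP_Ju^{-1}$, with $u\in W_0$ chosen so that $\mu'=u^{-1}\mu$ is dominant for $M_J$. The Newton point of $g^0$ in $M$ is the average $\bar\mu$ of $\mu$ under the Weyl group of $M$. Averaging \eqref{alcove} over this group shows that $u^{-1}\bar\mu$ is dominant. So $g^0$ has no break point in $J$.

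By \eqref{alcove}, the coweight $\mu'+\rho^\vee$ is dominant. If $\lambda=v\mu'$ with $v\in W_0$, it follows that $\lambda-\mu'\le\rho^\vee-v\rho^\vee\le2\rho^\vee$. For $i\notin J$, the weight $u\varpi_i$ is a rational character of $M$. Hence $\langle\varpi_i,\nu_g\rangle\ge\langle u\varpi_i,\mu\rangle=\langle\varpi_i,\mu'\rangle$ for all $g\in I_MxI_M$, and so for all $g\in IxI$.
\end{proof}

\section{Newton strata near model elements}\label{sec:models}

This section studies families in $\eW$ that go to infinity along the center of a Levi subgroup. Its main result is Proposition~\ref{flat}.

\subsection{Models}

For $J\subseteq\{1,\dots,r\}$, let $\Lambda_J$ be the group of $\zeta\in X_*(T)$ with $\langle\alpha_j,\zeta\rangle=0$ for all $j\in J$. The \emph{depth} of $\zeta\in\Lambda_J$ is $\min_{i\notin J}\langle\alpha_i,\zeta\rangle$, where an empty minimum is $\infty$.

\begin{definition}\label{model}
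A \emph{model} is a pair $(J,\dot x_0)$ such that
\begin{enumerate}
\item $\dot x_0\in N_G(T)(F)$ normalizes $M=M_J$, and
\item every element of $I_M\dot x_0$ is conjugate to $\dot x_0$ under $I_M$.
\end{enumerate}
\end{definition}

Fix a model, and put $N=N_J$ and $\dot x_\zeta=\dot x_0t^\zeta$ for $\zeta\in\Lambda_J$. Since $t^\zeta$ is central in $M$, condition (2) also holds for $\dot x_\zeta$. Write $x_0=wt^\mu$, and let $\mu'$ be the $M$-dominant coweight in the orbit of $\mu$ under the Weyl group of $M$. Choose $n_1$ so that, for $\zeta$ of depth at least $n_1$, the coweight $\mu'+\zeta$ is dominant and
\begin{equation}\label{contract}
\dot x_\zeta\,(N(F)\cap K_j)\,\dot x_\zeta^{-1}\subseteq K_{j+1}\quad\text{for all } j\ge1.
\end{equation}
In this section $\zeta$ always has depth at least $n_1$. Thus $\dot x_\zeta\in Kt^{\mu'+\zeta}K$.

\begin{lemma}\label{retract}
Let $g\in I\dot x_\zeta$. There is a morphism $R\colon I\to I_MI_{N^-}$ with $R(1)=1$ such that $R(z)g$ is conjugate to $zg$ under $I$ for every $z\in I$.
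\end{lemma}

\begin{proof}
Write $z=uy$ with $u\in I_N\subseteq K_1$ and $y\in I_MI_{N^-}$, and put $\Psi(z)=y\,g\sigma(u)g^{-1}$. Then $\Psi(z)g=u^{-1}zg\sigma(u)$. If $u\in K_j$, then $\Psi(z)\in yK_{j+1}$ by \eqref{contract}. So $\Psi(z)\equiv z$ modulo $K_j$, and the $I_N$-component of $\Psi(z)$ lies in $K_{j+1}$. The iterates of $\Psi$, and the conjugating elements, therefore stabilize modulo each $K_j$. Let $R$ be their limit.
\end{proof}

\subsection{A degeneration}

Fix real numbers $\beta_1,\dots,\beta_r\ge0$, and put
\[ Z_\zeta=\{z\in I\mid\gap_i(z\dot x_\zeta)\ge\beta_i\text{ for all } i\}. \]

\begin{lemma}\label{degen}
For $\zeta$ of sufficiently large depth, $Z_\zeta$ is a fixed set $Z_\infty$. If $Z_\zeta\ne\emptyset$ for some $\zeta$ of depth at least $n_1$, then $1\in Z_\infty$ and $\codim_1Z_\infty\le\codim Z_\zeta$.
\end{lemma}

\begin{proof}
Choose $\xi\in\Lambda_J$ of positive depth, and put $\theta=q\xi-w^{-1}\xi\in\Lambda_J$. For $c\in k^\times$ and $z\in I$, put $z_c=\xi(c)^{-1}z\xi(c)$. Then $\xi(c)^{-1}z\dot x_\zeta\,\sigma(\xi(c))=z_c\,\dot x_\zeta\theta(c)$. Hence
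\[ Z_\zeta(c):=\xi(c)^{-1}Z_\zeta\,\xi(c)=\{z\in I\mid\gap_i(z\dot x_\zeta\theta(c))\ge\beta_i\text{ for all } i\}. \]
Up to a scalar in $k^\times$, the operator $\phi_i(z\dot x_\zeta\theta(c))$ equals
\[ t^{f\langle\varpi_i,\mu'\rangle}\,z\dot x_0\,E_i(\zeta,c)\,\sigma, \]
where $E_i(\zeta,c)$ acts on the weight space of $-f\varpi_i+\gamma$ by $t^{\langle\gamma,\zeta\rangle}c^{\langle\gamma,\theta\rangle}$. Here $\gamma$ is a sum of positive roots. As the depth of $\zeta$ grows, $E_i(\zeta,c)$ converges $t$-adically, uniformly in $c$, to the projection $E_i^\infty$ onto the weight spaces with $\gamma\in\mathbb Z\Phi_J$. By Lemma~\ref{katz}, for large depth all the sets $Z_\zeta(c)$ equal the set $Z_\infty$ defined by the $E_i^\infty$. This proves the first assertion.

Now let $Z_\zeta\ne\emptyset$. We claim that there is an $l\in I_M\cap Z_\infty$ with $\codim_lZ_\infty\le\codim Z_\zeta$ in each of the following cases:
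\[ \text{(a) $\theta$ has positive depth;}\qquad\text{(b) $\zeta$ has large depth.} \]
In case (a), the operator $E_i(\zeta,c)$ is polynomial in $c$, with value $E_i^\infty$ at $c=0$. By Lemma~\ref{katz}, the sets $Z_\zeta(c)$ and $Z_\infty$ are the fibers of a closed admissible subset of $I\times\mathbb A^1$. In case (b) this holds with the constant family.

By Lemmas~\ref{retract} and~\ref{cosets}(1), there is a $y=l\bar u\in Z_\zeta$, with $l\in I_M$ and $\bar u\in I_{N^-}$, such that $\codim_yZ_\zeta=\codim Z_\zeta$. The local codimension of $Z_\zeta(c)$ at $y_c$ is the same for all $c\ne0$. The map $c\mapsto y_c$ extends to $\mathbb A^1$, with value $l$ at $0$. The claim follows from Chevalley's semicontinuity of fiber dimension. Its proof did not use Definition~\ref{model}(2).

Case (a) applies after $q$ is replaced by a large power of $q$. For that power, we conclude that $Z_\infty\ne\emptyset$ and $\codim Z_\infty\le\codim Z_\zeta$. Each of these codimensions is a minimum of codimensions of Newton strata. By Theorem~\ref{quoted}(1) and (3), the same conclusion therefore holds for the original $q$.

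Case (b), for the original $q$, now gives an $l\in I_M\cap Z_\infty$ with $\codim_lZ_\infty=\codim Z_\infty$. By Definition~\ref{model}(2) and Lemma~\ref{cosets}(1), we may replace $l$ by $1$.
\end{proof}

\subsection{Components of maximal excess}

\begin{prop}\label{flat}
There is an $n_0\ge n_1$, depending only on the model, with the following property. For each $\zeta$ of depth at least $n_0$ there is a class $[b_\zeta]$, with all gaps at most $n_0$, such that for every $g\in K_{n_0}\dot x_\zeta$:
\begin{enumerate}
\item $[g]\le[b_\zeta]$, and
\item $g$ lies in the closure of $Ix_\zeta I\cap[b]$ whenever $[g]\le[b]\le[b_\zeta]$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{bound}, the excess attains a maximum $E$ on the union of all $Ix_\zeta I$ with $\zeta$ of depth at least $n_1$. Let it be attained at $g_0\in Ix_{\zeta_0}I$. Put $\beta_i=\gap_i(g_0)$ and $L_0=L(g_0)$. Then $\codim Z_{\zeta_0}\le L_0-E$.

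Let $\zeta$ have large depth. By Lemmas~\ref{degen} and~\ref{cosets}(1), the set
\[ \{g\in Ix_\zeta I\mid\gap_i(g)\ge\beta_i\text{ for all } i\} \]
has a component $Y$ through $\dot x_\zeta$ with $\codim Y\le L_0-E$. We have $L(b_Y)\ge L_0$. By \eqref{generic} and the maximality of $E$, both inequalities are equalities. Put $b_\zeta=b_Y$, so that its gaps are at most $L_0$.

Take $n_0\ge DL_0$, and large enough for the previous paragraph to apply. By \eqref{level}, the connected group $K_{n_0}$ preserves the displayed set, and hence preserves $Y$. Thus $g\in Y$, which gives (1).

For (2), let $Z$ be a component of $Y\cap\cN_{\le b}$ through $g$. Lemma~\ref{purity} shows that $Z$ has codimension at most $L(b)-E$ in $Ix_\zeta I$. By \eqref{generic} and the maximality of $E$, we get $L(b_Z)\le L(b)$. Since $[b_Z]\le[b]$, (N3) forces $[b_Z]=[b]$.
\end{proof}

\section{Approximation by model elements}\label{sec:approx}

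We now show that every sequence in $G(F)$ is close to a model along an ultrafilter.

Fix a nonprincipal ultrafilter on $\mathbb N$. The terms \emph{almost all}, \emph{bounded}, and \emph{tends to} refer to this ultrafilter. The bounded sequences in $F$, modulo those tending to $0$, form a field $\bF$ on which $\sigma$ acts bijectively. A bounded sequence in $G(F)$ has an image in $G(\bF)$, which is trivial exactly when the sequence tends to $1$. Every element of $G(\bF)$ arises in this way, since this is true for $T$ and for the root groups. The same holds for $M_J$, $N_J$, and $N_J^-$.

For arbitrary sequences in $G(F)$, write $(g_m)\approx(g'_m)$ if $g_m'=s_mh_mg_m\sigma(h_m)^{-1}$ for almost all $m$, where $(h_m)$ is bounded and $s_m$ tends to $1$. This is an equivalence relation. Multiplying on either side by a sequence that tends to $1$ preserves the equivalence class.

\begin{prop}\label{approx}
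For every sequence $(g_m)$ in $G(F)$ there are a model $(J,\dot x_0)$, with $x_0=wt^\mu$, elements $\zeta_m\in\Lambda_J$, and $\xi\in\Lambda_J$ of positive depth such that:
\begin{enumerate}
\item $(g_m)\approx(\dot x_0t^{\zeta_m})$, and
\item for each integer $e\ge1$, the element $\zeta_m+e(w^{-1}\xi-\xi)$ has depth at least $e$ for almost all $m$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: passing to the limit.} After conjugating by $K$, assume that $g_m\in Kt^{\lambda_m}$ with $\lambda_m$ dominant. Let $H$ be the set of $j$ for which $\langle\alpha_j,\lambda_m\rangle$ is bounded, and hence constant for almost all $m$. Then $g_m=y_mt^{\zeta_m}$, where $(y_m)$ is bounded, $\zeta_m\in\Lambda_H$, and $\langle\alpha_i,\zeta_m\rangle$ tends to $\infty$ for $i\notin H$. The equivalence class of $(y_mt^{\zeta_m})$ depends only on the image $y\in G(\bF)$ of $(y_m)$. It is unchanged by the three moves
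\begin{equation}\label{moves}
y\mapsto ly\sigma(l)^{-1},\qquad y\mapsto y\bar u,\qquad y\mapsto uy,
\end{equation}
where $l\in M_H(\bF)$, $\bar u\in N_H^-(\bF)$, and $u\in N_H(\bF)$. For the first, $t^{\zeta_m}$ is central in $M_H$. For the second, $t^{-\zeta_m}\bar u_mt^{\zeta_m}$ tends to $1$. For the third, $u_my_mt^{\zeta_m}$ is conjugate to $y_mt^{\zeta_m}\sigma(u_m)$, and $t^{\zeta_m}\sigma(u_m)t^{-\zeta_m}$ tends to $1$.

\emph{Step 2: the canonical parabolic.} In Steps 2 and 3 we identify groups with their $\bF$-points. Let $\pi\colon P_H^-\to M_H$ be the projection. Define parabolic subgroups by
\[ Q_0=G,\qquad Q_{i+1}=\sigma^{-1}\big(\pi(y^{-1}Q_iy\cap P_H^-)\big)N_H. \]
Then $Q_1=P_H$, and the sequence decreases strictly until it becomes constant. The first move in \eqref{moves} replaces every $Q_i$ by $lQ_il^{-1}$. So we may assume that the final term is a standard parabolic $P_J$. Then every $Q_i=P_{J_i}$ is standard.

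By the Bruhat decomposition, $y=b_1\dot ab_2\bar u$ with $b_1\in B$, $\dot a\in N_G(T)(\mathbb F_q)$, $b_2\in B\cap M_H$, and $\bar u\in N_H^-$. The definition of $Q_{i+1}$ gives $b_2^{-1}(\dot a^{-1}Q_i\dot a\cap M_H)b_2=Q_{i+1}\cap M_H$. The right side contains $b_2$, so
\begin{equation}\label{Qi}
\dot a^{-1}Q_i\dot a\cap M_H=Q_{i+1}\cap M_H\quad\text{for all } i.
\end{equation}
For large $i$, this shows that $a\Phi_J=\Phi_J$ and $\dot ab_2\dot a^{-1}\in P_J$. Using the second move, we may assume that $y\in P_J\dot a$. Multiplying $a$ on the left by an element of the Weyl group of $M_J$, we may also assume that $a$ permutes the simple roots of $M_J$.

Choose $\xi\in\Lambda_J$ with $\langle\alpha_j,\xi\rangle=f(r-i)$ for $j\in J_i\setminus J_{i+1}$. It has positive depth. Let $j\in J_i\setminus J_{i+1}$ with $i\ge1$. By \eqref{Qi}, the root $-a\alpha_j$ is not a root of $Q_i$. So $a\alpha_j$ is positive and involves a simple root outside $J_i$. Therefore
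\begin{equation}\label{increase}
\langle a\alpha_j,\xi\rangle>\langle\alpha_j,\xi\rangle\quad\text{for all } j\in H\setminus J.
\end{equation}

\emph{Step 3: removing the unipotent part.} Write $y=uy_0$ with $u\in N_J$ and $y_0\in M_J\dot a$. For $s\ge1$, let $N^s$ be generated by the root groups with $\langle\alpha,\xi\rangle\ge s$. It is normalized by $M_J$, and $N^1=N_J$. Suppose that $u\in N^s$, and write $u=u'u''$ with $u'\in N_H$ and $u''\in N^s\cap M_H$. The third and first moves replace $y$ by
\[ y_0\sigma(u'')=\big(y_0\sigma(u'')y_0^{-1}\big)\,y_0. \]
By \eqref{increase}, the first factor on the right lies in $N^{s+1}$. After finitely many steps we reach $y=y_0$.

\emph{Step 4: the Levi part.} We now have $(g_m)\approx(l_m\dot at^{\zeta_m})$, with $(l_m)$ bounded in $M(F)$ and $M=M_J$. The map $\delta=\operatorname{Ad}(\dot a)\circ\sigma$ is the Frobenius of an unramified form of $M$, and it preserves $I_M$. We use three facts about this group.
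\begin{itemize}
\item Every $\delta$-conjugacy class contains a representative $\dot z$ of a straight element of the extended affine Weyl group \cite[Theorem 3.7]{He1}.
\item For such $z$, the set $I_M\dot zI_M$ is a single $\delta$-conjugacy class under $I_M$; see \cite[Proposition 4.5]{He1} and \cite[Theorem 1.3]{Nie}.
\item All elements of a bounded subset of the class of $\dot z$ can be $\delta$-conjugated to $\dot z$ by elements of one bounded set \cite[Proposition 5.1]{HV}.
\end{itemize}
A bounded set meets finitely many classes, so almost all $l_m$ lie in the class of one $\dot z$. Put $\dot x_0=\dot z\dot a$. Then $(J,\dot x_0)$ is a model and (1) holds. Finally, $w^{-1}\xi=a^{-1}\xi$. So (2) follows from \eqref{increase} for the indices in $H\setminus J$, and from the growth of $\zeta_m$ for the indices outside $H$.
\end{proof}

\section{Newton strata in small cosets}\label{sec:cosets}

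The following theorem combines Sections~\ref{sec:models} and~\ref{sec:approx}. It is essential for our application that the level $n$ is arbitrary.

\begin{thm}\label{balls}
For every $n\ge1$ there is a positive integer $C(n)$ with the following property. Let $g\in Kt^\lambda K$ and $\kappa(b)=\kappa(g)$, and suppose that
\[ \min\{\gap_i(b),C(n)\}=\min\{\gap_i(g),C(n)\}\quad\text{for all } i. \]
\begin{enumerate}
\item If $[g]\le[b]$, then $g$ lies in the closure of $K_ng\cap[b]$.
\item In all cases, $K_ng\cap[b]\ne\emptyset$.
\end{enumerate}
\end{thm}

\begin{proof}
Call sequences $g_m\in Kt^{\lambda_m}K$ and $b_m\in G(F)$ \emph{matched} if $\kappa(b_m)=\kappa(g_m)$ and there is a set $A$ of indices such that:
\begin{itemize}
\item for $i\in A$, the numbers $\gap_i(g_m)$ and $\gap_i(b_m)$ are bounded and are equal for almost all $m$;
\item for $i\notin A$, both tend to $\infty$.
\end{itemize}
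If the theorem fails for some $n$, then counterexamples for the constants $1,2,3,\dots$ form matched sequences. So it suffices to prove that, for matched sequences and every $n$, statements (1) and (2) hold for almost all $m$. All assertions below are meant for almost all $m$.

Conjugating $g_m$ by a bounded sequence changes $\lambda_m$ by a bounded amount, so the sequences remain matched. The conclusion for the new sequence, for all $n$, implies the conclusion for the old one. By Proposition~\ref{approx}, we may thus assume that $g_m=s_m\dot x_{\zeta_m}$, where $s_m$ tends to $1$. We may also increase $n$. By \eqref{level}, we can therefore assume that $\gap_i$ is constant on $K_ng_m$ for each $i\in A$.

Let $n_0$ be as in Proposition~\ref{flat}, and fix $e\ge\max\{n,n_0\}$. Put
\[ \zeta_m'=\zeta_m+e(w^{-1}\xi-\xi),\qquad g_m'=t^{e\xi}g_mt^{-e\xi}. \]
Then $\zeta'_m$ has depth at least $n_0$, and $g_m'\in K_{n_0}\dot x_{\zeta'_m}$. Gaps taken in $Ix_{\zeta_m'}I$ differ from gaps taken with respect to $\lambda_m$ by a bounded amount.

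Apply Lemma~\ref{retract} to $g_m'$, and define a morphism on $I$ by
\[ \psi(z)=t^{-e\xi}R(z)\,g_m'\,t^{e\xi}. \]
Then $\psi(1)=g_m$ and $[\psi(z)]=[zg_m']$. Write $R(z)=l\bar u$ with $l\in I_M$ and $\bar u\in I_{N^-}$. Since $t^{-e\xi}\bar ut^{e\xi}$ and $s_m$ lie in $K_n$, we have $\psi(z)\in K_nl\dot x_{\zeta_m}$. By Definition~\ref{model}(2), it follows that
\begin{equation}\label{psi}
\psi(I)\subseteq\cT_n(g_m).
\end{equation}

To prove (1), suppose that $[g_m]\le[b_m]$. We claim that $[b_m]\le[b_{\zeta_m'}]$. For $i\in A$ we have $\gap_i(b_m)=\gap_i(g_m)\ge\gap_i(b_{\zeta'_m})$. For $i\notin A$, the gap of $b_m$ tends to $\infty$, while that of $b_{\zeta_m'}$ is bounded. This proves the claim. By Proposition~\ref{flat} and Lemma~\ref{cosets}(1), the identity lies in the closure of $\{z\in I\mid zg_m'\in[b_m]\}$. Applying $\psi$, we see that $g_m$ lies in the closure of $\cT_n(g_m)\cap[b_m]$. Lemma~\ref{cosets}(2) now gives (1), for all matched sequences.

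To prove (2), let $g_m^0\in Ix_{\zeta'_m}I$ be given by Lemma~\ref{minimal}. At its break points the gaps of $g_m'$ are bounded, so these break points lie in $A$. The element $g^0_m$ is conjugate to an element of $Ig'_m$, and hence by \eqref{psi} to some $g_m''\in K_ng_m$. For $i\in A$ we have $\gap_i(g_m'')=\gap_i(g_m)=\gap_i(b_m)$. Thus $[g_m'']\le[b_m]$ by (N2), and the sequences $(g_m'')$ and $(b_m)$ are matched. By (1), the coset $K_ng_m''=K_ng_m$ meets $[b_m]$.
\end{proof}

\section{The varieties $X_x(b)$ and $X_x(\bas)$}\label{sec:main}

We first show that the excess depends only on data of bounded level. We then prove Theorems~\ref{A}--\ref{C}.

\subsection{Local constancy of the excess}

\begin{prop}\label{local}
There is an $n$ with the following property. Let $\dot x=\dot ut^\lambda\dot v$, where $\lambda$ is dominant and $\dot u,\dot v\in G(\mathbb F_q)$ represent elements of $W_0$. For $z\in I$, the excess $\ex(z\dot x)$ depends only on $\dot u$, $\dot v$, the coset $K_nz$, and the numbers $\min\{\langle\alpha_i,\lambda\rangle,n\}$.
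\end{prop}

\begin{proof}
Put $n'=DC(1)$, $C'=n'\dim G+\ell(w_0)$, and $n=DC'$. Let $g=z\dot x$, let $[b]$ be the generic class of $K_{n'}g$, and put $\beta_i=\gap_i(b)$. The coset $K_{n'}z$ has codimension at most $n'\dim G$ in $I$. Applying \eqref{bound} and Lemma~\ref{cosets}(1) at a general point of $K_{n'}g$ gives $L(b)\le C'$. Hence $\beta_i\le C'$ for all $i$.

By \eqref{level}, the gaps of $g$ and $b$ agree after truncation at $C(1)$. The same is then true of all classes between $[g]$ and $[b]$. Since $K_1\subset I$, Theorem~\ref{balls}(1) shows that the hypothesis of Lemma~\ref{lift} holds. With Lemma~\ref{cosets}(1), we obtain
\begin{equation}\label{formula}
\ex(z\dot x)=\sum_i\lceil\beta_i\rceil-\codim_z\{y\in I\mid\gap_i(y\dot x)\ge\beta_i\text{ for all } i\}.
\end{equation}

Consider the functions $\tau_i(y)=\min\{\gap_i(y\dot x),C'\}$ on $I$. The number $\beta_i$ is the minimum of $\tau_i$ on $K_{n'}z$. So the right side of \eqref{formula} is determined by $z$ and these functions. By \eqref{level}, the value $\tau_i(y)$ depends only on $\phi_i(y\dot x)$ modulo $t^n$. Now $t^{f\langle\varpi_i,\lambda\rangle}t^\lambda$ acts on the weight space of $-f\varpi_i+\gamma$ by $t^{\langle\gamma,\lambda\rangle}$. Modulo $t^n$, this depends only on the numbers $\min\{\langle\alpha_j,\lambda\rangle,n\}$. Thus the $\tau_i$ are $K_n$-invariant and depend on $\lambda$ only through these numbers. The result follows from \eqref{formula}.
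\end{proof}

\subsection{Proofs of the comparison theorems}

\begin{proof}[Proof of Theorem~\ref{C}]
Every element of $IxI$ is conjugate under $I$ to an element of $I\dot x$, and $I$ normalizes $K_n$. So by Proposition~\ref{local}, the excess is constant on every coset $K_ng$. For $g=h^{-1}b\sigma(h)$, the number in the theorem equals $\ex(g)+\ell(x)-\langle\rho,\lambda\rangle$, by Theorem~\ref{quoted}(1) and (N3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $n$ be as in Proposition~\ref{local}, and put $C=\max\{n,DC(n)\}$. The formula of Iwahori and Matsumoto has the form $\ell(x)=\sum_{\alpha>0}|\langle\alpha,\lambda\rangle+c_\alpha|$, where $c_\alpha\in\{0,\pm1\}$ depends only on $u$ and $v$. Hence $\ell(x)-\langle2\rho,\lambda\rangle=\ell(x')-\langle2\rho,\lambda'\rangle$. By \eqref{Dex} and symmetry, it suffices to show that every value of the excess on $I\dot x\cap[b]$ is also taken on $I\dot x'\cap[b']$.

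Let $z\dot x\in[b]$. The operators $\phi_i(z\dot x)$ and $\phi_i(z\dot x')$ agree modulo $t^C$. By \eqref{level} and the hypothesis, the gaps of $z\dot x'$ and of $b'$ agree after truncation at $C(n)$. Theorem~\ref{balls}(2) provides $z'\in K_nz$ with $z'\dot x'\in[b']$. By Proposition~\ref{local}, we have $\ex(z'\dot x')=\ex(z\dot x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
If $\kappa(b)\ne\kappa(x)$, then both varieties are empty. Otherwise $\gap_i(\bas)\ge\gap_i(b)\ge C$, so $\cD(x,b)=\cD(x,\bas)$ by Theorem~\ref{B}. This is the stated equality.

Since $\Phi$ is irreducible, there is a $c>0$ with $\langle\varpi_i,\lambda\rangle\ge c\langle2\rho,\lambda\rangle$ for all $i$ and all dominant $\lambda$. Thus $\gap_i(b)\ge c(\ell(x)-\ell(w_0))-\langle\rho,\nu_b\rangle$. We may take $N_b=\ell(w_0)+(C+\langle\rho,\nu_b\rangle)/c$.
\end{proof}

\section{Explicit results in the shrunken Weyl chambers}\label{sec:shrunken}

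This section proves Theorems~\ref{D} and~\ref{E}, and ends with a question about the optimal range.

\subsection{The range $\nu_b\le\lambda-2\rho^\vee$}

Let $\mathcal C$ be the dominant Weyl chamber. For $u\in W_0$, let $\lambda_u$ be the sum of the fundamental coweights $\varpi_i^\vee$ with $u\alpha_i>0$. The \emph{shrunken Weyl chamber} of $u$ is $u(\lambda_u+\mathcal C)$. The next proof moves the base point to the apex of this chamber. It is a pointwise form of the reductions used in \cite{GH,He2,Sad}.

\begin{proof}[Proof of Theorem~\ref{D}]
By Lemma~\ref{lift} and \eqref{Dex}, it suffices to show that $g\in\overline{\cN_{b'}}$ whenever $g\in IxI$, $[g]\le[b']$, and $\nu_{b'}\le\lambda-2\rho^\vee$. We may assume that $g=z\dot x$ with $z\in I$.

Let the alcove of $x$ lie in $u(\lambda_u+\mathcal C)$. The base alcove lies in $u(\lambda_u-\mathcal C)$. Put $h=\dot ut^{\lambda_u}$, a $\sigma$-fixed element of the adjoint group, and put $K'=hKh^{-1}$. The group $hU(\cO)h^{-1}$ fixes the base alcove, and $hU^-(\cO)h^{-1}$ fixes the alcove of $x$. So the open neighborhood $\Omega=hU(\cO)T(\cO)U^-(\cO)h^{-1}$ of $1$ in $K'$ satisfies $z\Omega\dot x\subseteq IxI$.

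For $\omega\in\Omega$, the element $z\omega\dot x$ is conjugate to $\omega g'$, where $g'=\dot x\sigma(z)$. Let $\lambda'$ be dominant with $h^{-1}g'h\in Kt^{\lambda'}K$. The triangle inequality for the Cartan decomposition gives
\[ \lambda\le\lambda_u+\lambda'-w_0\lambda_u\le\lambda'+2\rho^\vee. \]
Hence $[g']\le[b']\le[t^{\lambda'}]$. In $Kt^{\lambda'}K$, the closure of the stratum of $[b']$ contains all strata of smaller classes \cite[Theorem 2]{Vie1}. The automorphism $\operatorname{Ad}(h)$ preserves each class. By Lemma~\ref{cosets}(1), the identity therefore lies in the closure of $\{\omega\in\Omega\mid\omega g'\in[b']\}$. Thus $g\in\overline{\cN_{b'}}$.
\end{proof}

\subsection{The $w_0$ position in type $A$}

Let $G=\mathrm{SL}_n$ with $n\ge2$, let $\dot x=t^\lambda\dot w_0$, and put $j_n=\lfloor(n-2)^2/4\rfloor$. Let $\Delta_i$ be the upper right $i\times i$ minor. Let $\mathcal U_n$ be the group of upper unitriangular matrices over $\cO$ that are congruent to $1$ modulo $t$. For a tuple $\beta=(\beta_1,\dots,\beta_{n-1})$ of positive integers with $\beta_i=\beta_{n-i}$, put
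\begin{align*}
Z_n(\beta)&=\{a\in\mathcal U_n\mid\val\Delta_i(a)=\beta_i\text{ for all } i\},\\
S_n(\beta)&=\Big\{\tbinom n2-\textstyle\sum_i\beta_i+\codim Z\ \Big|\ Z\text{ a component of } Z_n(\beta)\Big\}.
\end{align*}
Here codimensions are taken in $\mathcal U_n$.

\begin{lemma}\label{minors}
If all $\langle\alpha_i,\lambda\rangle$ are large compared with $\beta$, then $\cD(x,t^\mu)=-S_n(\beta)$ for $\mu=\lambda-\sum_i\beta_i\alpha_i^\vee$.
\end{lemma}

\begin{proof}
For $z\in I$, the element $z\dot x$ is conjugate to $\dot w_0zt^\lambda$. On $\bigwedge^i\cO^n$, the operator $t^{-(\lambda_{n-i+1}+\dots+\lambda_n)}\dot w_0zt^\lambda\sigma$ has smallest slope $\gap_{n-i}(z\dot x)$. Modulo a high power of $t$ it equals $\dot w_0zE\sigma$, where $E$ is the projection onto the lowest weight line. For this operator of rank one, $s(\dot w_0zE\sigma)=\val\Delta_i(z)$. By Lemma~\ref{katz}, we have $z\dot x\in[t^\mu]$ if and only if $\val\Delta_i(z)=\beta_i$ for all $i$. Now $I=B^-(\cO)\,\mathcal U_n$, and the first factor does not affect these valuations. Since $\ell(x)=\langle2\rho,\lambda\rangle-\binom n2$, the result follows from \eqref{Dex} and Lemma~\ref{cosets}(1).
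\end{proof}

By Theorem~\ref{B} and Lemma~\ref{minors}, there is a set $S_n$ such that
\[ S_n=-\cD(x,1)=S_n(m,\dots,m) \]
for all sufficiently regular $\lambda$ and all large $m$. Let $\beta^0_i=i(n-i)$, so that $\sum_i\beta_i^0\alpha_i^\vee=2\rho^\vee$. Theorem~\ref{D} gives
\begin{equation}\label{sandwich}
S_n\subseteq-\cD(x,b)\subseteq S_n(\beta^0)\quad\text{whenever }\nu_b\le\lambda-2\rho^\vee.
\end{equation}
The next three lemmas show that the two outer sets coincide.

\begin{lemma}\label{upper}
We have $S_n(\beta^0)\subseteq\{0,\dots,j_n\}$.
\end{lemma}

\begin{proof}
Nonnegativity follows from \eqref{bound}. Let $a\in\mathcal U_n$ and $i\le n/2$. Then $t^i$ divides $\Delta_i(a)$. Jacobi's identity gives $\Delta_{n-i}(a)=\pm\Delta_i(a^{-1})$, and $a^{-1}\equiv2-a$ modulo $t^2$. Hence $\Delta_{n-i}(a)\equiv\pm\Delta_i(a)$ modulo $t^{i+1}$. The conditions $\val\Delta_i\ge\beta^0_i$, for $1\le i<n$, are therefore given by
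\[ \textstyle\sum_i\beta_i^0-\lfloor n^2/4\rfloor-\lfloor(n-1)/2\rfloor \]
equations. This number bounds the codimension of every component of $Z_n(\beta^0)$. Finally, $\binom n2-\lfloor n^2/4\rfloor-\lfloor(n-1)/2\rfloor=j_n$.
\end{proof}

\begin{lemma}\label{recursion}
For $n\ge4$, we have $(n-3)+S_{n-2}\subseteq S_n$.
\end{lemma}

\begin{proof}
Let $\Omega\subset\mathcal U_n$ be defined by $\val a_{1,n-1}=1$ and $\val a_{1n}\ge2$. It meets $Z_n(m,\dots,m)$ in an open subset. We change coordinates on $\Omega$, keeping the first row and column $n-1$.

For $i,j\in\Sigma=\{2,\dots,n-2,n\}$, put $a'_{ij}=a_{ij}-a_{i,n-1}a_{1j}/a_{1,n-1}$. The matrix $a'$ is congruent to $1$ modulo $t$. So $a'=la''$ uniquely, with $l$ lower triangular and congruent to $1$, and with $a''\in\mathcal U_{n-2}$. Pivoting at the entry $(1,n-1)$ gives
\[ \val\Delta_i(a)=1+\val\Delta_{i-1}(a'')\quad\text{for }2\le i\le n-2. \]
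For $i<j$ in $\Sigma$, the coefficient of $t^c$ in $a''_{ij}-a_{ij}$ depends only on the entries that we keep and on coefficients of order less than $c$. So the entries of $a''$ may replace these $a_{ij}$ as coordinates.

The only remaining entry is $a_{n-1,n}$. The minor $\Delta_{n-1}(a)=\pm(a^{-1})_{1n}$ is an affine function of it. On $\Omega$, its linear coefficient has valuation $1$ and its constant term lies in $t^2\cO$. So $\Delta_{n-1}(a)/t\in t\cO$ may replace $a_{n-1,n}$ as a coordinate.

In these coordinates, $\Omega\cap Z_n(m,\dots,m)$ is the product of $Z_{n-2}(m-1,\dots,m-1)$ with an irreducible set. The conditions on $\Delta_1$ and $\Delta_{n-1}$ contribute $(m-1)+(m-2)$ to the codimension. An element $j\in S_{n-2}$ thus gives the element
\[ j+\tbinom n2-\tbinom{n-2}2-(n-1)m+(n-3)(m-1)+(2m-3)=j+n-3 \]
of $S_n$.
\end{proof}

The last lemma develops the method of \cite[Section 5]{GH}. It uses two results on the affine Weyl group.
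\begin{itemize}
\item \cite[Corollary 2.5.3]{GH} Let $s$ be a simple affine reflection with $\ell(sys)=\ell(y)-2$. Up to universal homeomorphism, $X_y(1)$ is the disjoint union of a closed $\mathbb A^1$-bundle over $X_{sys}(1)$ and an open $\mathbb G_m$-bundle over $X_{sy}(1)$.
\item \cite[Theorem 1.1.2]{GH}, \cite[Corollary 12.2]{He1} Let $y=t^\mu w$ lie in the shrunken Weyl chamber of $u$, and put $\eta(y)=u^{-1}wu$. Then $X_y(1)\ne\emptyset$ if and only if $\eta(y)$ has full support. In that case $\dim X_y(1)=\frac12(\ell(y)+\ell(\eta(y)))$.
\end{itemize}
The second result shows that $0\in S_n$ for all $n\ge2$.

\begin{lemma}\label{initial}
For $n\ge3$, we have $\{0,\dots,n-3\}\subseteq S_n$.
\end{lemma}

\begin{proof}
Start at a generic point of the base alcove near the origin. Move in the direction $\rho^\vee$ until a wall belonging to a simple root has been crossed. This gives a gallery $y_0=1,y_1,y_2,\dots$, with $y_j=y_{j-1}s_j$. Let $\gamma_j$ be the positive root of the $j$th wall. A root of height $c$ is first met at time close to $1/c$. So the heights make their first appearances in the order $n-1,n-2,\dots,1$.

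Put $x_j=y_j^{-1}xy_j$. For $\lambda$ sufficiently regular, counting the walls between the alcoves $y_j$ and $xy_j$ gives $\ell(x_j)=\ell(x)-2j$. Repeated reduction yields open subsets $\emptyset=O_0\subseteq O_1\subseteq\cdots$ of $X_x(1)$ with
\[ \dim(O_j\setminus O_{j-1})=j+\dim X_{s_jx_{j-1}}(1). \]
We have $s_jx_{j-1}=y_j^{-1}(xr_j)y_j$, where $r_j$ is the reflection in the $j$th wall. For $\lambda$ sufficiently regular this element is shrunken, and $\eta(s_jx_{j-1})=w_0s_{\gamma_j}$.

If $\gamma_j$ is the highest root, this permutation fixes $1$, so $O_j=O_{j-1}$. Otherwise it sends $1$ to $n$ or $n$ to $1$, and so has full support. Its length is $\ell(w_0)-2\hgt\gamma_j+1$. Hence
\[ \dim(O_j\setminus O_{j-1})=\langle\rho,\lambda\rangle-(\hgt\gamma_j-1). \]
For $1\le c\le n-2$, take the first $j$ with $\hgt\gamma_j=c$. The open set $O_j$ has dimension $\langle\rho,\lambda\rangle-(c-1)$. So $X_x(1)$ has a component of this dimension.
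\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
We have $j_2=j_3=0$, and $j_n=(n-3)+j_{n-2}$ for $n\ge4$. Lemmas~\ref{recursion} and~\ref{initial} give $\{0,\dots,j_n\}\subseteq S_n$ by induction. By Lemma~\ref{upper}, all three sets in \eqref{sandwich} equal $\{0,\dots,j_n\}$.
\end{proof}

\subsection{The optimal range}

The bound $\lambda-2\rho^\vee$ in Theorems~\ref{D} and~\ref{E} cannot be relaxed. Let $x=t^\lambda w_0$ with $\lambda$ sufficiently regular, and let $\mu$ be dominant. By \cite[Theorem 1.3]{Sch}, the equality $\dim X_x(t^\mu)=\langle\rho,\lambda-\mu\rangle$ requires an increasing path from $w_0$ to $1$ in the double Bruhat graph, of length $\ell(w_0)$ and weight $\lambda-\mu$. Such a path uses every positive root with a positive label, so $\mu\le\lambda-2\rho^\vee$.

Theorem~\ref{E} shows that, for one family, Theorem~\ref{A} holds in this optimal range. We have not been able to decide whether it does in general.

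\begin{question}
Is $\cD(x,b)=\cD(x,\bas)$ for all $x\in W_0t^\lambda W_0$ and all $b$ with $\nu_b\le\lambda-2\rho^\vee$?
\end{question}

\end{document}
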